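\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\st}{\mathrm{St}}
\newcommand{\opp}{\mathrm{Opp}}
\newcommand{\hull}{\mathrm{hull}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\blfootnote[1]{\begingroup\renewcommand\thefootnote{}\footnote{#1}\addtocounter{footnote}{-1}\endgroup}

\begin{document}

\title{Higher rank spaces do not embed into $L^1$\\ or into products of hyperbolic graphs}
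\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an irreducible symmetric space of non-compact type or thick locally finite Euclidean building of rank at least two has no quasi-isometric embedding into $L^1$, and that the $L^1$-distortion of a net in its ball of radius $R$ has order exactly $\sqrt{\log R}$. The obstruction also applies to finite products of hyperbolic graphs and quasi-median graphs, which need not be locally finite or finite dimensional. As an application, there is a two-dimensional CAT(0) group that embeds quasi-isometrically into no CAT(0) cube complex, no graph product with its syllable metric, and no mapping class group. The same is true of $\mathrm{SL}_3(\ZZ)$.
\end{abstract}

\tableofcontents

\section{Introduction}
\blfootnote{\textbf{MSC 2020} Primary: 20F65. Secondary: 51F30, 46B85, 51E24, 22E40.}
\blfootnote{\textbf{Key words and phrases}: quasi-isometric embedding, cut metric, Euclidean building, higher rank lattice, graph product.}

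A successful way to study a group is to place it, without distortion, inside a product of tree-like spaces. Hyperbolic groups \cite{BDS07}, Coxeter groups \cite{DJ99}, many relatively hyperbolic groups \cite{MS13}, and mapping class groups \cite{BBF15,Hum17} all embed quasi-isometrically into finite products of trees. Graph products over infinite graphs provide a much larger supply of targets. The Cayley graph of a graph product $\Gamma\G$ with respect to its vertex groups is a quasi-median graph \cite{Gen17}, possibly of infinite dimension. Oyakawa \cite{Oya24} showed that, for a connected graph $\Gamma$ of girth more than 20, the extension graph $\Gamma^e$ behaves like the quasi-trees of metric spaces of \cite{BBF15} and is hyperbolic whenever $\Gamma$ is. It is natural to ask how much of non-positive curvature can be seen in such spaces. For example, does every CAT(0) group embed quasi-isometrically into a finite product of them?

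Since trees, quasi-median graphs, and CAT(0) cube complexes carry $L^1$-metrics, this is largely a question about embeddings into $L^1$. The two best known obstructions to such embeddings are expanders and the Heisenberg group \cite{CK10a}. Neither is available here, because CAT(0) groups have Property A \cite{Lin26} and the Heisenberg group does not embed quasi-isometrically into a CAT(0) space \cite{Pau01}.

We show that the answer is negative already for the most classical examples. By a \emph{higher rank space} we mean an irreducible symmetric space of non-compact type of rank at least two, or an irreducible thick locally finite Euclidean building of dimension at least two. Buildings are not assumed to be algebraic or to have any automorphisms. For a finite metric space $M$, let $c_1(M)$ be the least distortion of an embedding of $M$ into $L^1$.

\begin{thm}\label{thm:distortion}
Suppose that $X$ is a higher rank space. Let $Z$ be a net in $X$ or, when $X$ is a symmetric space, an orbit of a lattice. Let $o\in Z$. Then there exists $C\ge1$ such that for every $R\ge2$,
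\[
C^{-1}\sqrt{\log R}\ \le\ c_1\big(Z\cap B(o,R)\big)\ \le\ C\sqrt{\log R}.
\]
\end{thm}

The upper bound is a standard consequence of finite Nagata dimension and is attained in Hilbert space. Thus the content of Theorem \ref{thm:distortion} is that $L^1$ does no better. The lower bound holds for a wider class of targets. We call a metric space \emph{$A$-almost $L^1$} if each of its $N$-point subsets is a subset of $L^1$ up to the additive error $A\log N$ (see Definition \ref{def:almost}). Every finite product of hyperbolic spaces and quasi-median graphs has this property for some $A$.

\begin{thm}\label{thm:main}
Let $X$, $Z$, and $o$ be as in Theorem \ref{thm:distortion}. There exists $C\ge1$ with the following property. Let $A,B\ge0$, $R\ge2$, and $0<\lambda\le1$. If $Y$ is $A$-almost $L^1$ and $f\colon Z\cap B(o,R)\to Y$ satisfies
\[
\lambda\, d(x,y)-B\le d(f(x),f(y))\le d(x,y)+B
\]
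for all $x,y$, then $\lambda\le C(1+A+B)/\sqrt{\log R}$.
\end{thm}

This determines which products of symmetric spaces and buildings embed.

\begin{cor}\label{cor:classification}
Let $X$ be a finite product of lines, irreducible symmetric spaces of non-compact type, and irreducible thick locally finite Euclidean buildings. The following are equivalent.
\begin{itemize}
\item[(1)] Every factor has rank one.
\item[(2)] $X$ embeds quasi-isometrically into a finite product of trees.
\item[(3)] $X$ embeds quasi-isometrically into $L^1$.
\item[(4)] $X$ embeds quasi-isometrically into a finite product of hyperbolic spaces.
\end{itemize}
\end{cor}

\begin{cor}\label{cor:groups}
Suppose that a group $H$ acts geometrically on a higher rank space, or is a lattice in a connected simple Lie group with finite center and real rank at least two. Then $H$ does not embed quasi-isometrically into any finite product of spaces from the following list:
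\begin{itemize}
\item[(1)] $L^1$, and $1$-skeleta of CAT(0) cube complexes of any dimension;
\item[(2)] graph products of arbitrary groups over arbitrary graphs, with the syllable metric;
\item[(3)] hyperbolic spaces, for example hyperbolic extension graphs;
\item[(4)] mapping class groups of surfaces of finite type.
\end{itemize}
\end{cor}

Corollary \ref{cor:groups} applies to $\mathrm{SL}_n(\ZZ)$ for $n\ge3$, and to cocompact lattices in $\mathrm{SL}_3(\mathbb{Q}_p)$, which act geometrically on two-dimensional CAT(0) complexes. For symmetric spaces the obstruction also survives in asymptotic cones, which gives the following.

\begin{thm}\label{thm:median}
A higher rank symmetric space does not embed quasi-isometrically into any geodesic coarse median space of finite rank.
\end{thm}

The earlier rigidity results that we know of concern equivariant maps, coarsely surjective maps, or targets of the same rank. Groups with Property (T) have bounded orbits on $L^1$ and on median spaces \cite{CDH10}, and higher rank lattices have only elementary actions on hyperbolic spaces \cite{Hae20}. Property (T) says nothing about non-equivariant maps, since hyperbolic groups with Property (T) do embed into $L^1$. Haettel \cite{Hae16} proved that higher rank spaces are not themselves coarse median, and Fisher and Whyte \cite{FW18} studied embeddings between spaces of equal rank. In our results the rank of the target is arbitrary.

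The closest work in method is on the Heisenberg group. The idea of showing that most cuts are almost monotone along lines is due to Cheeger and Kleiner \cite{CK10b} and to Lee and Raghavendra \cite{LR10}, the latter building on the coarse differentiation of \cite{EFW12}. Cheeger, Kleiner, and Naor \cite{CKN11} made it quantitative by a stability theorem for monotone sets. Naor and Young \cite{NY18} obtained the sharp bound $\sqrt{\log R}$ for the five-dimensional Heisenberg group. These results do not apply to $X$, whose Heisenberg subgroups of isometries are exponentially distorted. Indeed, the complex hyperbolic plane also has such a subgroup, and it embeds into $L^1$.

Our obstruction comes from the way flats are glued together. At most scales, a cut of $X$ meets a flat plane in approximately a half-plane. If two planes share a half-plane and the boundary line of the cut runs into the shared part, then the cut looks the same in both. In a higher rank space, two planes that branch along a line can also be joined by a short chain of planes that branch only in other directions. A straight line cannot be parallel to the branching of both kinds. Hence no straight cut separates the two planes, although they diverge linearly. The exponent $1/2$ comes from a sharp stability statement for half-planes (Proposition \ref{prop:stability}).

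Section \ref{sec:prelim} collects definitions and known facts. Section \ref{sec:cuts} concerns subsets of the plane. In Section \ref{sec:planes} we turn it into a distortion bound for random families of planes. We construct such families in symmetric spaces in Section \ref{sec:symmetric} and in buildings in Section \ref{sec:buildings}, which proves Theorems \ref{thm:main} and \ref{thm:median}. Theorem \ref{thm:distortion} and the corollaries are deduced in Section \ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

The letters $C$ and $c$ denote positive constants that may change from line to line. Products of metric spaces carry the sum metric, and hyperbolic spaces are geodesic.

\subsection{Cuts and almost $L^1$ spaces}

A \emph{net} in a metric space is a uniformly discrete, coarsely dense subset. The \emph{distortion} of an injective map is the product of the Lipschitz constants of the map and its inverse. For a subset $S$ of a set $M$, the \emph{cut metric} of $S$ is the pseudo-metric $|\one_S(x)-\one_S(y)|$.

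\begin{thm}[{\cite[Section 4.2]{DL97}}]\label{thm:cuts}
If $M$ is finite and $g\colon M\to L^1$ is a map, then $\|g(x)-g(y)\|_1$ is a linear combination of cut metrics on $M$ with non-negative coefficients.
\end{thm}

\begin{defn}\label{def:almost}
Let $A\ge0$. A metric space $Y$ is \emph{$A$-almost $L^1$} if for every finite non-empty $M\subset Y$, there exists $g\colon M\to L^1$ such that
\[
\big|\,\|g(x)-g(y)\|_1-d(x,y)\,\big|\le A\log|M|\quad\text{for all }x,y\in M.
\]
\end{defn}

\begin{lem}\label{lem:examples}
The following hold.
\begin{itemize}
\item[(1)] The vertex set of a quasi-median graph is $0$-almost $L^1$.
\item[(2)] Every hyperbolic space is $A$-almost $L^1$ for some $A$.
\item[(3)] If $Y_i$ is $A_i$-almost $L^1$ for $i=1,2$, then $Y_1\times Y_2$ is $(A_1+A_2)$-almost $L^1$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Each hyperplane partitions the vertices into sectors, and the distance between two vertices is the number of hyperplanes separating them \cite[Section 2]{Gen17}. So the metric is half the sum of the cut metrics of all sectors. (2) By the tree approximation theorem \cite[Chapitre 2, Th\'eor\`eme 12]{GH90}, a set of $N\ge2$ points in a $\delta$-hyperbolic space maps to a finite metric tree with additive error at most $C\delta\log N$. Finite metric trees embed isometrically into $L^1$. (3) Take the direct sum of the maps for the two projections of $M$.
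\end{proof}

\subsection{Euclidean buildings}\label{subsec:buildings}

We follow \cite{AB08}. Let $X$ be an irreducible thick locally finite Euclidean building of dimension at least two, with its CAT(0) metric. Let $\Sigma$ be the model Coxeter complex and $W$ the affine Weyl group.

\begin{defn}
A \emph{chart} is a type-preserving isometric embedding $\phi\colon\Sigma\to X$. A wall of $\Sigma$ \emph{cuts} a set $K$ of chambers if $K$ has chambers on both sides of it. For non-empty $K$, let $\hull(K)$ be the set of chambers lying in every half-apartment that contains $K$. We call $K$ \emph{convex} if $K=\hull(K)$.
\end{defn}

The sets $K$ and $\hull(K)$ are cut by the same walls, and the hull of a finite set is finite. We use three standard facts.
\begin{itemize}
\item[(B1)] A map from a set of chambers of $\Sigma$ to the chambers of $X$ that preserves Weyl distance extends to a chart \cite[Theorem 5.73]{AB08}.
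\item[(B2)] Two charts that agree on a set of chambers agree on its hull, because a minimal gallery is determined by its ends and its type. The set of points where two charts agree is also metrically convex, because $X$ is CAT(0).
\item[(B3)] For each wall $w$ of $\Sigma$ there exists $q_w\ge2$, depending only on the $W$-orbit of $w$, such that every chart maps every panel in $w$ to a panel that lies in exactly $q_w+1$ chambers \cite[Section 2]{Par06}.
\end{itemize}

\section{Cuts of the plane}\label{sec:cuts}

This section has two independent parts. In Section \ref{subsec:stability} we show that a set which is almost convex and has almost convex complement is close to a half-plane. In Section \ref{subsec:chains} we compare half-planes that almost agree on prescribed regions.

Let $D(p,r)$ be the closed disc in $\RR^2$ with center $p$ and radius $r$, and put $D_r=D(0,r)$. All subsets of $\RR^2$ are measurable and $|E|$ is the area of $E$. We count $\emptyset$ and $\RR^2$ as half-planes and call the others \emph{proper}.

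\subsection{Stability of half-planes}\label{subsec:stability}

\begin{defn}
Let $E\subset\RR^2$. A triple $(x,y,t)\in\RR^2\times\RR^2\times[0,1]$ is a \emph{violation} for $E$ if
\[
\one_E(x)=\one_E(y)\neq\one_E(w),\quad\text{where } w=(1-t)x+ty.
\]
For a bounded convex set $Q$, let $\tau_Q(E)$ be the measure of the set of violations with $x,y\in Q$. Put $\tau(E)=\tau_{D_{100}}(E)$ and $\sigma(E)=|D_{100}\cap E|\cdot|D_{100}\setminus E|$.
\end{defn}

\begin{rem}\label{rem:tau}
These quantities do not change when $E$ is replaced by its complement. For fixed $t$, the substitution $x=w-th$, $y=w+(1-t)h$ has Jacobian $1$. Since $\max\{t,1-t\}\ge1/2$, we also have $|\tau_Q(E)-\tau_Q(E')|\le6|Q|\cdot|(E\sd E')\cap Q|$.
\end{rem}

\begin{lem}\label{lem:small}
If $D(z,2)\subset D_{100}$ and $|E\cap D(z,2)|\le1/18$, then $|E\cap D(z,1)|\le2\tau(E)$.
\end{lem}

\begin{proof}
Let $w\in E\cap D(z,1)$ and $t\in[1/3,2/3]$. The set of $h\in D_1$ for which $w-th$ or $w+(1-t)h$ lies in $E$ has area at most $2\cdot9/18=1$. Every other $h\in D_1$ gives a violation. Hence $\tau(E)\ge\frac13(\pi-1)|E\cap D(z,1)|$.
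\end{proof}

Lemma \ref{lem:compact} is a form of the classification of monotone subsets of Euclidean space (compare \cite{CK10b}).

\begin{lem}\label{lem:compact}
There exists $\tau_0\in(0,1]$ such that every $E$ with $\tau(E)\le\tau_0$ satisfies $|(E\sd H)\cap D_{100}|\le1/18$ for some half-plane $H$.
\end{lem}

\begin{proof}
Suppose that $E_n$ are counterexamples with $\tau(E_n)\to0$. We may assume that $\one_{E_n}$ converges weak$^*$ in $L^\infty(D_{100})$ to a function $g$ with $0\le g\le1$. The indicator of a violation for $E$ equals
\[
\one_E(w)+\one_E(x)\one_E(y)-\one_E(w)\one_E(x)-\one_E(w)\one_E(y).
\]
For $0<t<1$, any two of $x,y,w$ are linear coordinates on $\RR^2\times\RR^2$. So the integral of each term converges, and rearranging the limit gives
\[
\iiint \Big(g(x)g(y)(1-g(w))+(1-g(x))(1-g(y))g(w)\Big)\,dx\,dy\,dt=0.
\]
Put $U=\{g>0\}$ and $\chi(w,t)=|\{h\mid w-th\in U,\ w+(1-t)h\in U\}|$. The function $\chi$ is continuous on $\RR^2\times(0,1)$, and $(1-g(w))\chi(w,t)=0$ almost everywhere. If $x,y$ are density points of $U$, possibly equal, and $0<t<1$, then $\chi((1-t)x+ty,t)>0$. Therefore $g=1$ almost everywhere near $(1-t)x+ty$.

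It follows that the density points of $\{g>0\}$ form an open convex set on which $g=1$ almost everywhere. Symmetrically, the density points of $\{g<1\}$ form an open convex set on which $g=0$ almost everywhere. These two sets are disjoint and cover almost all of $D_{100}$, so $g=\one_H$ almost everywhere for a half-plane $H$. Weak$^*$ convergence of indicators to an indicator implies convergence in $L^1$, which is a contradiction.
\end{proof}

We now improve Lemma \ref{lem:compact} to a square root bound. A slightly curved half-plane shows that the exponent cannot be improved.

\begin{prop}\label{prop:stability}
There is an absolute constant $C$ such that for every $E\subset\RR^2$, there exists a half-plane $H$ with
\[
|(E\sd H)\cap D_1|\le C\big(K\tau(E)+K^{-1}\sigma(E)\big)\quad\text{for all }K\ge1.
\]
\end{prop}

\begin{proof}
Write $\tau=\tau(E)$. We may assume $\tau\le\tau_0$, since the left side is at most $\pi$. Let $H_0$ be given by Lemma \ref{lem:compact}. If $\partial H_0$ misses $D_2$, we apply Lemma \ref{lem:small} to $E$ or its complement and take $H=H_0$. Assume that $\partial H_0$ meets $D_2$. Then $\sigma(E)\ge1$. Since $\sqrt\tau\le K\tau+K^{-1}$, it is enough to find $H$ with $|(E\sd H)\cap D_1|\le C\sqrt\tau$.

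Take orthonormal coordinates $(u,v)$ centered at a point of $\partial H_0\cap D_2$ in which $H_0=\{v<0\}$. The original disc $D_1$ lies in $Q_0=[-3,3]^2$. Put $Q=[-6,6]\times[-30,30]$. Cover $Q\cap\{|v|\ge2\}$ by a bounded number of unit discs centered in this set. Applying Lemma \ref{lem:small} to $E$ or its complement on each disc shows that $E\sd H_0$ has area at most $C\tau$ in $Q\cap\{|v|\ge2\}$. Let $E'$ agree with $E$ on $\{|v|<2\}$ and with $H_0$ elsewhere. Then
\[
|(E\sd E')\cap Q|\le C\tau\quad\text{and}\quad\tau_Q(E')\le C\tau
\]
by Remark \ref{rem:tau}. By Fubini's theorem, there exist $u_1\in[-6,-5]$ and $u_2\in[5,6]$ such that
\begin{equation}\label{eq:slice}
\big|\{(v_1,v_2,t)\in[-30,30]^2\times[0,1]\mid((u_1,v_1),(u_2,v_2),t)\text{ is a violation for }E'\}\big|\le C\tau.
\end{equation}
Define $b_i=\int(\one_{E'}-\one_{H_0})(u_i,v)\,dv$ for $i=1,2$.

Let $w=(u,v)\in Q_0$ and $t=(u-u_1)/(u_2-u_1)\in[1/6,5/6]$. For $h\in[-30,30]$, put $x_h=(u_1,v-th)$ and $y_h=(u_2,v+(1-t)h)$. These points lie in $Q$ and $w=(1-t)x_h+ty_h$. As $h$ varies, the second coordinate of each of them covers $[-2,2]$. Hence
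\[
\int_{-30}^{30}\one_{E'}(x_h)\,dh=30+\frac{b_1-v}{t},\qquad
\int_{-30}^{30}\one_{E'}(y_h)\,dh=30+\frac{b_2-v}{1-t}.
\]
The function $\ell(w)=v-(1-t)b_1-tb_2$ is affine in $(u,v)$, and we obtain
\[
\int_{-30}^{30}\big(1-\one_{E'}(x_h)-\one_{E'}(y_h)\big)\,dh=\frac{\ell(w)}{t(1-t)}.
\]
The integrand is $1$ when neither point is in $E'$, is $-1$ when both are, and is $0$ otherwise. Let $H=\{\ell<0\}$. For $w\in(E'\sd H)\cap Q_0$, the set of $h$ for which $(x_h,y_h,t)$ is a violation therefore has measure at least $|\ell(w)|$. The substitution $(v,h)\mapsto(v_1,v_2)$ has Jacobian $1$ and $du\le12\,dt$, so \eqref{eq:slice} gives
\[
\int_{(E'\sd H)\cap Q_0}|\ell|\le C\tau.
\]
For every $s>0$ we have $|Q_0\cap\{|\ell|\le s\}|\le12s$, and hence $|(E'\sd H)\cap Q_0|\le12s+C\tau/s$. Optimizing $s$ finishes the proof.
\end{proof}

\subsection{Chains of half-planes}\label{subsec:chains}

\begin{defn}
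A \emph{transverse system} is a sequence $U_0,\dots,U_k$ ($k\ge1$) of proper closed half-planes whose boundaries pass through the origin, such that $\partial U_0\ne\partial U_i$ for every $i\ge1$. For any sequence indexed by $0,\dots,k$, the index $-1$ means $k$.
\end{defn}

\begin{lem}\label{lem:chain}
For every transverse system there exist $\rho\in\NN$ and $C$ such that all half-planes $H_0,\dots,H_k$ satisfy
\[
|(H_0\sd H_k)\cap D_1|\le C\sum_{i=0}^k|(H_{i-1}\sd H_i)\cap U_i\cap D_\rho|.
\]
\end{lem}

\begin{proof}
Let $3\theta$ be the least angle between $\partial U_0$ and the lines $\partial U_i$ with $i\ge1$, and take $\rho\ge3+3/\sin\theta$. Write a proper half-plane as $\{\langle x,\nu\rangle>b\}$ with $|\nu|=1$, and measure the distance between two of them by $|\nu-\nu'|+|b-b'|$. We first observe the following.
\begin{itemize}
\item[$(\ast)$] Suppose that $\partial H$ meets $D_2$ and makes an angle at least $\theta$ with $\partial U_i$. If $|(H\sd H')\cap U_i\cap D_\rho|\le\epsilon<1$, then $H'$ is proper and is at distance at most $C\epsilon$ from $H$.
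\end{itemize}
Indeed, there is $z\in\partial H$ with $D(z,1)\subset U_i\cap D_\rho$. Comparing the areas of $H$ and $H'$ in this disc shows that $\partial H'$ passes within $\epsilon$ of $z$. Translating $\partial H'$ to pass through $z$ changes an area of at most $2\epsilon$ in the disc. So the angle between the normals is at most $3\epsilon$, and $(\ast)$ follows.

Let $\epsilon$ be the sum in the statement. We may assume that it is smaller than any fixed positive constant. If $\partial H_0$ and $\partial H_k$ both miss $D_1$, then $(H_0\sd H_k)\cap D_1$ is empty or all of $D_1$, and the term $i=0$ excludes the latter. Otherwise, after reversing the chain if necessary, $\partial H_0$ meets $D_1$.

If $\partial H_0$ makes an angle at least $\theta$ with $\partial U_0$, then $(\ast)$ with $i=0$ shows that $H_k$ is at distance at most $C\epsilon$ from $H_0$. If not, then $\partial H_0$ makes an angle at least $2\theta$ with every $\partial U_i$, $i\ge1$. Since $\epsilon$ is small, we can apply $(\ast)$ for $i=1,\dots,k$ in turn and reach the same conclusion. In both cases $|(H_0\sd H_k)\cap D_1|\le C\epsilon$.
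\end{proof}

\section{Twisted families of planes}\label{sec:planes}

In this section we prove Theorem \ref{thm:twisted}, from which all our lower bounds follow. Fix a transverse system $U_0,\dots,U_k$, let $\rho$ be as in Lemma \ref{lem:chain}, and put $\Lambda=100\rho$. Constants depend only on this system. For $n\ge1$, put
\[
L=2^{n+3},\qquad I_n=\ZZ^2\cap[-L,L]^2,\qquad J_n=\ZZ^2\cap[-5\Lambda L,5\Lambda L]^2.
\]
All random maps below take only countably many values.

\begin{defn}\label{def:twisted}
Let $\kappa\ge1$ and $B,\lambda>0$. An \emph{$(n,\kappa,B,\lambda)$-twisted family} in a metric space $Y$ consists of a random map $F\colon J_n\to Y$ and, for each $p\in I_n$, jointly distributed random maps $F_0,\dots,F_k\colon J_n\to Y$ satisfying the following four conditions.
\begin{itemize}
\item[(1)] $\EE\,d(F(x),F(y))\le B|x-y|$ for all $x,y\in J_n$.
\item[(2)] The law of each $F_i$ is at most $\kappa$ times the law of $F$.
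\item[(3)] $\EE\,d(F_{i-1}(x),F_i(x))\le B$ for all $0\le i\le k$ and $x\in J_n\cap(p+U_i)$.
\item[(4)] $\EE\,d(F_0(x),F_k(x))\ge\lambda\,d(x,p+U_0)-B$ for all $x\in J_n$.
\end{itemize}
\end{defn}

\begin{thm}\label{thm:twisted}
If an $A$-almost $L^1$ space contains an $(n,\kappa,B,\lambda)$-twisted family, then $\lambda\le C\kappa(A+B)/\sqrt n$.
\end{thm}

We extend maps on $J_n$ to the square $[-5\Lambda L,5\Lambda L]^2$ by $F(x)=F(\lfloor x\rfloor)$. With $w=(1-t)x+ty$, define
\begin{align*}
S(F;p,r)&=\avg_{x,y\in D(p,r)}d(F(x),F(y)),\\
T(F;p,r)&=\avg_{x,y\in D(p,r),\ t\in[0,1]}\big(d(F(x),F(w))+d(F(w),F(y))-d(F(x),F(y))\big).
\end{align*}
Both integrands are non-negative.

\subsection{The inequality at one scale}

\begin{prop}\label{prop:one scale}
Let $Y$ be $A$-almost $L^1$ and let $F_0,\dots,F_k\colon J_n\to Y$ be maps. For all $p\in I_n$, $2\le r\le L$, and $K\ge1$,
\begin{align*}
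\avg_{x\in D(p,r)}d(F_0(x),F_k(x))\le{}& C\sum_{i=0}^k\big(K\,T(F_i;p,\Lambda r)+K^{-1}S(F_i;p,\Lambda r)\big)\\
&+C\sum_{i=0}^k\ \avg_{x\in D(p,\Lambda r)\cap(p+U_i)}d(F_{i-1}(x),F_i(x))+CKA\log r.
\end{align*}
\end{prop}

\begin{proof}
The maps take at most $Cr^2$ values on $D(p,\Lambda r)$. Replacing $d$ on these values by a pseudo-metric induced from $L^1$ changes each average by at most $CA\log r$. The averages are linear in $d$. So by Theorem \ref{thm:cuts}, it suffices to prove the inequality without the last term for the cut metric of a set $M\subset Y$.

Let $E_i$ be the image of $F_i^{-1}(M)$ under $x\mapsto(x-p)/r$. For the cut metric, $T(F_i;p,\Lambda r)$ and $S(F_i;p,\Lambda r)$ are fixed positive multiples of $\tau(\rho^{-1}E_i)$ and $\sigma(\rho^{-1}E_i)$. By Proposition \ref{prop:stability}, there are half-planes $H_i$ with
\[
|(E_i\sd H_i)\cap D_\rho|\le C\big(K\,T(F_i;p,\Lambda r)+K^{-1}S(F_i;p,\Lambda r)\big).
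\]
Lemma \ref{lem:chain} and the triangle inequality for symmetric differences give
\[
|(E_0\sd E_k)\cap D_1|\le C\sum_{i=0}^k|(E_i\sd H_i)\cap D_\rho|+C\sum_{i=0}^k|(E_{i-1}\sd E_i)\cap U_i\cap D_\Lambda|.
\]
Together these are the required inequality.
\end{proof}

\subsection{Summing over scales}

Put $r_j=2^{j+3}$ for $1\le j\le n$. The point of the next lemma is that its bound does not depend on $n$.

\begin{lem}\label{lem:telescope}
If a random map $F$ satisfies Definition \ref{def:twisted} (1), then
\[
\sum_{j=1}^n\frac1{r_j}\avg_{p\in I_n}\EE\,T(F;p,\Lambda r_j)\le CB.
\]
\end{lem}

\begin{proof}
Write $e(x,y)=\EE\,d(F(x),F(y))$, so that $e(x,y)\le B(|x-y|+2)$ for real points $x,y$. Let $Q=[-2\Lambda L,2\Lambda L]^2$. For $|h|\le2\Lambda L$, define
\begin{align*}
\psi(h)&=\avg_{x\in Q}e(x,x+h),\\
\delta(h)&=\avg_{x\in Q,\ t\in[0,1]}\big(e(x,x+th)+e(x+th,x+h)-e(x,x+h)\big)\ge0.
\end{align*}
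The discs $D(p,\Lambda r_j)$ with $p\in I_n$ lie in $Q$, and each point belongs to at most $Cr_j^2$ of them. Hence $\avg_p\EE\,T(F;p,\Lambda r_j)\le Cr_j^{-2}\int_{|h|\le2\Lambda r_j}\delta(h)\,dh$, and the sum in the statement is at most
\[
C\int_{|h|\le2\Lambda L}\delta(h)\min\{1,|h|^{-3}\}\,dh.
\]
The region $|h|\le1$ contributes at most $CB$. In polar coordinates, it remains to bound $\int_1^{2\Lambda L}\delta(s\theta)s^{-2}\,ds$ for each unit vector $\theta$.

Put $\Psi(s)=\int_0^s\psi(u\theta)\,du$. Since $|(Q+th)\setminus Q|\le|Q|\cdot|h|/L$, for $s\ge1$ we have
\[
\delta(s\theta)\le\frac{2\Psi(s)}{s}-\psi(s\theta)+\frac{3Bs^2}{L}.
\]
After division by $s^2$, the first two terms on the right are the derivative of $-\Psi(s)/s^2$. Therefore the integral is at most $\Psi(1)+6\Lambda B\le CB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
Apply Proposition \ref{prop:one scale} with $r=r_j$ to the maps attached to $p$, and take expectations. The average of $d(x,p+U_0)$ over $D(p,r)$ is $2r/(3\pi)$, and $2r/(3\pi)-\sqrt2\ge r/10$ for $r\ge16$. So condition (4) shows that the left side is at least $\lambda r_j/10-B$.

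On the right side, conditions (1) and (2) give
\[
\EE\,T(F_i;p,\Lambda r_j)\le\kappa\,\EE\,T(F;p,\Lambda r_j),\qquad\EE\,S(F_i;p,\Lambda r_j)\le C\kappa Br_j.
\]
If $x\in p+U_i$, then the unit square $\lfloor x\rfloor+[0,1]^2$ has a vertex in $p+U_i$. So (1), (2), and (3) give $\EE\,d(F_{i-1}(x),F_i(x))\le4\kappa B$. Dividing by $r_j$ and averaging over $p$, we obtain
\[
\frac\lambda{10}\le\frac{C\kappa K}{r_j}\avg_{p\in I_n}\EE\,T(F;p,\Lambda r_j)+\frac{C\kappa B}K+\frac{C\kappa B+CKA\log r_j}{r_j}.
\]
Summing over $j$ and using Lemma \ref{lem:telescope} gives $\lambda n\le C\kappa(A+B)(K+n/K)$. Take $K=\sqrt n$.
\end{proof}

\section{Symmetric spaces and their lattices}\label{sec:symmetric}

Throughout this section, $X$ is a higher rank symmetric space, $G$ is the identity component of its isometry group, and $o\in X$. We prove Theorem \ref{thm:main} for $X$ and Theorem \ref{thm:median}.

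\subsection{The chain given by a commutator}

The Lie algebra of $G$ contains $\mathfrak{sl}_3(\RR)$ or $\mathfrak{sp}_4(\RR)$ \cite[Proposition I.1.6.2]{Mar91}. Take root vectors $X_1,X_2$ for the two simple roots in the first case, and for two orthogonal short roots in the second. Then $X_3=[X_1,X_2]$ is non-zero and commutes with $X_1$ and $X_2$. The two roots are linearly independent, so there are commuting elements $A_1,A_2$ with $[A_i,X_j]=\delta_{ij}X_j$ for $i,j\in\{1,2\}$. Define
\[
a(q)=\exp(q_1A_1+q_2A_2)\quad(q\in\RR^2),\qquad u_j(s)=\exp(sX_j)\quad(j=1,2,3).
\]
We use the transverse system with $k=4$ given by
\[
U_0=\{q_1+q_2\ge0\},\qquad U_1=U_3=\{q_1\ge0\},\qquad U_2=U_4=\{q_2\ge0\}.
\]
For $p\in\RR^2$ and $0\le i\le 4$, let $g_i(p)$ be the product of the first $i$ factors in
\[
u_1(e^{p_1})\,u_2(e^{p_2})\,u_1(-e^{p_1})\,u_2(-e^{p_2})=u_3(e^{p_1+p_2}).
\]

\begin{lem}\label{lem:commutator}
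For all $p,q,q'\in\RR^2$, the following hold.
\begin{itemize}
\item[(1)] $d(a(q)o,a(q')o)\le C|q-q'|$.
\item[(2)] $d(g_{i-1}(p)a(q)o,\ g_i(p)a(q)o)\le C$ if $0\le i\le4$ and $q\in p+U_i$.
\item[(3)] $d(a(q)o,\ g_4(p)a(q)o)\ge c\,d(q,p+U_0)-C$.
\end{itemize}
\end{lem}

\begin{proof}
Part (1) holds because $a$ is a smooth homomorphism. Conjugating by $a(q)$, the distances in (2) and (3) become the displacement of $o$ under $u_1(\pm e^{p_1-q_1})$, $u_2(\pm e^{p_2-q_2})$, or $u_3(e^{p_1+p_2-q_1-q_2})$. This gives (2). For (3), note that $\mathrm{Ad}(u_3(s))A_1=A_1-sX_3$ and that $d(o,ho)\ge c\log\|\mathrm{Ad}(h)\|-C$ for all $h\in G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for symmetric spaces]
There is a random element $g\in G$ such that
\begin{equation}\label{eq:integrable}
\EE\,d(go,o)\le C\quad\text{and}\quad\EE\,d(gho,Z)\le C\ \text{ for every }h\in G.
\end{equation}
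If $Z$ is a net, take $g=1$. If $Z$ is an orbit of a lattice, let $H$ be the intersection of that lattice with $G$. Choose a coset in $H\backslash G$ by the invariant probability measure, and let $g$ be a measurably chosen representative that minimizes $d(go,o)$. Then \eqref{eq:integrable} follows from right invariance of the measure and integrability of $d(go,Ho)$ on $H\backslash G$ (see \cite[Section 5]{KM99} or \cite[Section 2]{Sha00}).

For $x\in X$, measurably choose a nearest point of $Z$. Let $\pi(x)$ be this point if it lies in $B(o,R)$, and put $\pi(x)=o$ otherwise. We claim that
\begin{equation}\label{eq:rounding}
\EE\,d(\pi(gho),gho)\le C\quad\text{whenever }d(ho,o)\le R/2.
\end{equation}
Put $\ell=d(go,o)+d(gho,Z)$. In the first case of the definition of $\pi$, the distance is at most $\ell$. In the second case we have $R\le\ell+R/2$, so the distance is at most $\ell+R/2\le2\ell$. Thus \eqref{eq:rounding} follows from \eqref{eq:integrable}.

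Let $N$ be the Heisenberg group generated by the subgroups $u_j(\RR)$. Fix a compact identity neighborhood $O\subset N$ containing $u_1(s)$ and $u_2(s)$ for $|s|\le1$. Given $n\ge1$, put $b=a(L,L)$. Let $\omega$ and $\omega'$ be Haar uniform in $bOb^{-1}$ and $bO^5b^{-1}$, independently of $g$. For $p\in I_n$, each of the four factors of $g_4(p)$ lies in $bOb^{-1}$. Since $N$ is unimodular, the law of $\omega g_i(p)$ is at most $\kappa=\mathrm{vol}(O^5)/\mathrm{vol}(O)$ times the law of $\omega'$.

There is a constant $C_1$ with $d(\omega'a(q)o,o)\le C_1L$ for all $q\in J_n$. Choose the largest $n$ with $C_1L\le R/2$. Since $\lambda\le1$, we may assume that $R$ is large, so that $n\ge c\log R$. Define
\[
F(q)=f\big(\pi(g\omega'a(q)o)\big),\qquad F_i(q)=f\big(\pi(g\omega g_i(p)a(q)o)\big).
\]
By Lemma \ref{lem:commutator} and \eqref{eq:rounding}, these maps form an $(n,\kappa,C(1+B),c\lambda)$-twisted family in $Y$. Theorem \ref{thm:twisted} gives the conclusion.
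\end{proof}

\subsection{Coarse median targets}

\begin{proof}[Proof of Theorem \ref{thm:median}]
Suppose that $f\colon X\to Y$ is a quasi-isometric embedding into a geodesic coarse median space of finite rank. Let $Y_\infty$ be an ultralimit of $(Y,d/m,f(o))$ as $m\to\infty$. It is bi-Lipschitz equivalent to a median metric space \cite[Theorem 6.9]{Bow18}, and median metric spaces embed isometrically into $L^1$-spaces \cite{CDH10}. So $Y_\infty$ has a bi-Lipschitz equivalent metric that is $0$-almost $L^1$.

Fix $n\ge1$. Let $P$ be the free nilpotent group of class two on the letters $x_j,y_j$ with $j\in\ZZ\cap[-L,L]$. Let $\eta_m\colon P\to G$ be the homomorphism with $\eta_m(x_j)=u_1(e^{mj})$ and $\eta_m(y_j)=u_2(e^{mj})$. For $\omega\in P$ we have $d(\eta_m(\omega)o,o)=O(m)$, so we can define
\[
F_\omega\colon J_n\to Y_\infty,\qquad F_\omega(q)=\lim_m f\big(\eta_m(\omega)a(mq)o\big).
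\]
Since $P$ has polynomial growth, its word balls satisfy $|P_{s+4}|\le2|P_s|$ for some radius $s$. Let $F=F_{\omega'}$ with $\omega'$ uniform in $P_{s+4}$. For $p\in I_n$, let $F_i=F_{\omega h_i}$, where $\omega$ is uniform in $P_s$ and $h_i$ is the prefix of length $i$ of $x_{p_1}y_{p_2}x_{p_1}^{-1}y_{p_2}^{-1}$.

We have $\eta_m(h_i)=g_i(mp)$. By Lemma \ref{lem:commutator}, these maps form an $(n,2,B,\lambda)$-twisted family, where $B$ and $\lambda>0$ do not depend on $n$. For large $n$ this contradicts Theorem \ref{thm:twisted}.
\end{proof}

\section{Euclidean buildings}\label{sec:buildings}

We now prove Theorem \ref{thm:main} for a building $X$, with the notation of Section \ref{subsec:buildings}. A building need not have root groups, so the commutator is replaced by a gallery of sectors and Haar measure is replaced by a counting measure on charts.

\subsection{Random charts}

\begin{lem}\label{lem:count}
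Let $K\subset K'$ be finite convex sets of chambers. The restriction of a chart to $K$ extends to the restriction of a chart to $K'$ in exactly $\prod q_w$ ways, where $w$ runs over the walls that cut $K'$ but not $K$.
\end{lem}

\begin{proof}
If $K\ne K'$, there are adjacent chambers $E\in K$ and $E'\in K'\setminus K$. The wall $w$ between them does not cut $K$, and it is the only new wall that cuts $\hull(K\cup\{E'\})$. By induction we may assume that $K'$ is this hull. By (B3) there are $q_w$ possible images of $E'$. Each of them gives a map on $K\cup\{E'\}$ that preserves Weyl distance, because $E'$ is farther than $E$ from every chamber of $K$. This map extends to $K'$ by (B1), and the extension is unique by (B2).
\end{proof}

By Lemma \ref{lem:count}, there is a measure $\mu$ on the space of charts such that
\begin{equation}\label{eq:mu}
\mu\{\phi\mid\phi|_K=\phi_0|_K\}=\prod_{w\text{ cuts }K}q_w^{-1}
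\end{equation}
for every chart $\phi_0$ and every finite convex $K$. It is invariant under precomposition with $W$. Prescribing the image of one chamber restricts $\mu$ to a probability measure.

\begin{lem}\label{lem:independent}
Suppose that convex sets $K$ and $K'$ share a chamber $E$ and that no wall cuts both. Then $\phi|_K$ and $\phi|_{K'}$ are independent given $\phi(E)$.
\end{lem}

\begin{proof}
We may assume that $K$ and $K'$ are finite. A wall cuts $\hull(K\cup K')$ if and only if it cuts exactly one of $K$ and $K'$. By (B2) and \eqref{eq:mu}, every pair of restrictions that occurs has probability equal to the product of the two marginal probabilities. These products sum to $1$ over all pairs, so every pair occurs.
\end{proof}

\subsection{The chain given by a gallery of sectors}

Let $v\in\Sigma$ be a special vertex and $Q$ a sector at $v$. Let $E$ be the chamber of $Q$ containing $v$, and $\st$ the set of all chambers containing $v$. Choose a reduced expression $s_1\cdots s_m$ for the longest element of the stabilizer of $v$, where each $s_j$ is the reflection in a wall of $Q$. For $0\le j\le m$, put
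\[
t_j=s_1\cdots s_j,\qquad Q_j=t_jQ,\qquad E_j=t_jE.
\]
Thus $Q_0=Q$, and $Q_m$ is the opposite sector. For $1\le j\le m$, let $V_j$ be the half-apartment that contains $Q_m$ and is bounded by the wall of $s_j$. Put $V_{2m+1-j}=V_j$.

Since $\Sigma$ is irreducible of dimension at least two, some wall through $v$ is not a wall of $Q$. Let $V_0$ be the side of this wall containing $Q_m$.

\begin{prop}\label{prop:gallery}
Fix a chamber $E_*\subset Q_m$ and a chamber $e_*$ of $X$, and let $\PP$ be the restriction of $\mu$ to $\{\phi(E_*)=e_*\}$. There exist jointly distributed random charts $\phi_0,\dots,\phi_{2m}$ satisfying the following, where $\kappa$ and $C$ depend only on $X$.
\begin{itemize}
\item[(1)] The law of each $\phi_j$ is at most $\kappa\PP$.
\item[(2)] $\phi_{j-1}=\phi_j$ on $V_j$ for $1\le j\le2m$, and $\phi_0=\phi_{2m}$ on $V_0$.
\item[(3)] $\EE\,d(\phi_0(y),\phi_{2m}(y))\ge d(y,V_0)-C$ for every $y\in\Sigma$.
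\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: a description of $\PP$.} For a chamber $e$ of $X$, let $\nu_e$ be the law of $\phi|_Q$ under $\mu$ given $\phi(E)=e$. The walls that cut $\st$ are the walls through $v$, and they cut no $Q_j$. Also, no wall cuts both $Q_0$ and $Q_m$. Apply Lemma \ref{lem:independent} to the pairs $(Q_j,\st)$ and $(Q_0,\hull(\st\cup Q_m))$. Together with $W$-invariance, this shows the following.
\begin{itemize}
\item[$(\ast)$] Under $\mu$, given $\phi|_{\st}$, the map $(\phi\circ t_j)|_Q$ has law $\nu_{\phi(E_j)}$ for each $j$, and the maps for $j=0$ and $j=m$ are independent.
\end{itemize}
Write $\xi=\phi|_{Q_m}$, and let $\opp(\xi)$ be the set of chambers at $\xi(v)$ that are opposite to $\xi(E_m)$ in the link. Since $\st=\hull\{E_0,E_m\}$, a chart with law $\PP$ is obtained in three steps: choose $\xi$, choose $e=\phi(E)$ uniformly in $\opp(\xi)$, and choose $\zeta=\phi|_Q$ with law $\nu_e$. Every wall cuts $Q_0\cup Q_m$, so these choices determine the chart by (B2). We denote it by $[\xi,\zeta]$.

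\emph{Step 2: joining two independent sectors.} Fix $\xi$ and $e\in\opp(\xi)$. In the link, a panel of a chamber in $\opp(\xi)$ contains exactly one chamber outside $\opp(\xi)$. By thickness, there is a gallery $e=e_0,e_1,\dots,e_m$ in $\opp(\xi)$ that has the same type as $E_0,\dots,E_m$ and satisfies $e_{j-1}\ne e_j$. Choose one as a function of $\xi(E_m)$ and $e$. Its type is reduced, so by (B1) and (B2) the map $E_j\mapsto e_j$ extends uniquely to the restriction of a chart to $\st$.

Let $\psi$ have the law $\mu$ conditioned on this restriction, and put $\zeta_j=(\psi\circ t_j)|_Q$. By $(\ast)$, the map $\zeta_j$ has law $\nu_{e_j}$, and $\zeta_0$ and $\zeta_m$ are independent. In particular, the charts $[\xi,\zeta_j]$ are defined almost surely. Since $t_j=t_{j-1}s_j$, the maps $\zeta_{j-1}$ and $\zeta_j$ agree on the face of $Q$ fixed by $s_j$. The metric convex hull of this face and $Q_m$ is $V_j$. Hence $[\xi,\zeta_{j-1}]$ and $[\xi,\zeta_j]$ agree on $V_j$.

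\emph{Step 3: closing the chain.} Let $V$ be the smallest half-apartment containing $V_0$ and $E$. Its boundary is parallel to $\partial V_0$ and at bounded distance from it. Let $\phi_0$ have law $\PP$, and let $\phi_{2m}$ be a conditionally independent copy given the restriction to $V$. These two charts agree on $V\supset V_0$, so they have the same $\xi$ and $e$.

Given $(\xi,e)$, choose $\zeta$ with law $\nu_{e_m}$ independently of both charts, and put $\phi_m=[\xi,\zeta]$. Given $(\xi,e)$, each of the pairs $(\phi_0|_Q,\zeta)$ and $(\phi_{2m}|_Q,\zeta)$ has the law of $(\zeta_0,\zeta_m)$. So we can join $\phi_0$ to $\phi_m$, and $\phi_{2m}$ to $\phi_m$, by sampling the chain of Step 2 conditionally on its two ends. This defines all $\phi_j$ and proves (2).

Given $\xi$, the law of $\phi_j|_Q$ is a convex combination of the measures $\nu_{e'}$ with $e'\in\opp(\xi)$. Under $\PP$ it is their uniform combination. So (1) holds with $\kappa$ equal to the largest number of chambers at a vertex, which is finite by (B3).

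\emph{Step 4: divergence.} Let $E'$ be a chamber outside $V$ with a panel in the wall $w=\partial V$. By Lemma \ref{lem:count}, given the restriction to $V$, the image of $E'$ is uniform among $q_w\ge2$ chambers. So $\phi_0(E')\ne\phi_{2m}(E')$ with probability at least $1/2$. On this event, the set where the two charts agree is exactly $V$, since it is convex and contains $V$.

Suppose that $y\notin V$ projects to the interior of a panel in $w$. The two images of the perpendicular from $w$ to $y$ leave a common panel orthogonally through different chambers. Their union is a local geodesic, hence a geodesic. Thus $d(\phi_0(y),\phi_{2m}(y))=2d(y,V)$, and by continuity this holds for all $y$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for buildings]
Take a special vertex as the origin of $\Sigma$, and fix $Q$ and $V_0,\dots,V_{2m}$ at this vertex. Choose a linear injection $\iota\colon\RR^2\to\Sigma$ that maps $\ZZ^2$ into the translation lattice of $W$, such that the sets $U_j=\iota^{-1}(V_j)$ form a transverse system. This is possible because $\partial V_0\ne\partial V_j$ for $j\ge1$, so the forbidden linear maps lie in finitely many proper algebraic subsets.

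Given $n\ge1$, choose a chamber $E_*$ at distance at most $CL$ from the origin that lies in $\iota(p)+Q_m$ for every $p\in I_n$. Let $e_*$ be a chamber containing $o$, and let $\phi$ have the corresponding law $\PP$. Let $\pi\colon X\to Z$ be a nearest point map. There is a constant $C_1$ with $d(\pi\phi\iota(q),o)\le C_1L$ for all $q\in J_n$. As before, we may assume that $R$ is large and choose $n\ge c\log R$ with $C_1L\le R$.

Put $F=f\pi\phi\iota$. For $p\in I_n$, apply Proposition \ref{prop:gallery} at the vertex $\iota(p)$ with the translated sector and half-apartments, and put $F_j=f\pi\phi_j\iota$. These maps form an $(n,\kappa,C(1+B),c\lambda)$-twisted family in $Y$, and Theorem \ref{thm:twisted} applies.
\end{proof}

\section{Sharpness and applications}\label{sec:applications}

\begin{proof}[Proof of Theorem \ref{thm:distortion}]
The lower bound is Theorem \ref{thm:main} with $Y=L^1$ and $A=B=0$.

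The upper bound is the usual sum over scales (compare \cite{Rao99}). The space $X$ has finite Nagata dimension \cite[Section 3]{LS05}. That is, there exist $N$ and $b$ such that for every $s>0$, there is a cover $\mathcal{U}_s$ of $X$ by sets of diameter at most $bs$ for which each set of diameter at most $s$ meets at most $N$ members. Define
\[
\Phi_s(x)=\big(\max\{0,\ s/4-d(x,U)\}\big)_{U\in\mathcal{U}_s}\in\ell^2(\mathcal{U}_s).
\]
This map is $\sqrt{2N}$-Lipschitz, and $\|\Phi_s(x)-\Phi_s(y)\|\ge s/4$ when $d(x,y)\ge(b+1)s$. Since $Z$ is uniformly discrete, the non-zero distances in $Z\cap B(o,R)$ occupy at most $C\log R$ dyadic scales. The orthogonal sum of the corresponding maps $\Phi_s$ has distortion at most $C\sqrt{\log R}$. Finally, finite subsets of Hilbert space embed isometrically into $L^1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classification}]
Lines and one-dimensional buildings are trees. A rank one symmetric space is quasi-isometric to a hyperbolic group, so it embeds into a finite product of trees by \cite{BDS07}. Hence (1) implies (2). Clearly (2) implies (3) and (4). The targets in (3) and (4) are $A$-almost $L^1$ for some $A$ by Lemma \ref{lem:examples}. After rescaling the target, a quasi-isometric embedding of a higher rank factor would satisfy the hypothesis of Theorem \ref{thm:main} for all $R$ with fixed $A$, $B$, and $\lambda$, which is impossible. So each of (3) and (4) implies (1).
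\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
The group $H$ is quasi-isometric to a set $Z$ as in Theorem \ref{thm:distortion}. This is the Milnor--\v{S}varc lemma for geometric actions, and the theorem of Lubotzky, Mozes, and Raghunathan \cite{LMR00} for non-uniform lattices. The $1$-skeleton of a CAT(0) cube complex is quasi-median, and so is the Cayley graph that defines the syllable metric of a graph product \cite[Proposition 8.2]{Gen17}. A mapping class group embeds quasi-isometrically into a finite product of hyperbolic spaces \cite{BBF15}. By Lemma \ref{lem:examples}, every finite product of spaces from the list therefore embeds quasi-isometrically into an $A$-almost $L^1$ space for some $A$. Theorem \ref{thm:main} with $R\to\infty$ shows that $Z$ does not.
\end{proof}

\begin{rem}
The spaces considered here have finite Nagata dimension, and our proof uses no failure of that property. So these results do not decide whether all CAT(0) groups have finite Assouad--Nagata dimension. See \cite{BCGO26} for that question.
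\end{rem}

\end{document}
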